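# Bounded Rationality Helps Two Players Correlate Exactly When Oblivious Transfer Exists

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose Alice and Bob may talk before they play a game of Chicken. If they are perfectly rational, the conversation can do no more than choose among the Nash equilibria. If computation is costly and oblivious transfer exists, it is known that they can do as well as with a trusted mediator.

We prove a converse for every finite two-player game. If players who discount computation time can reach *any* equilibrium outcome outside the convex hull of the Nash equilibria, then oblivious transfer exists for infinitely many security parameters. This gives a zero-one law. Either talk leaves that convex hull in no game, or infinitely often it achieves every rational correlated equilibrium of every game.

The proof rests on a general dichotomy: after any efficient conversation, either each player can estimate the other's beliefs to any constant accuracy, or the conversation yields oblivious transfer. We also show that no information-theoretic reduction using only the players' actions can give our theorem, and that a constant-round private protocol for any non-trivial finite function implies infinitely-often oblivious transfer.

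## 1 Introduction

A theory of bounded rationality should tell us when limits on computation change the outcome of a game. Fortnow and Santhanam [7] proposed discounting each player's payoff by its computation time. They showed that the equilibrium payoffs of one game, the Factoring game, reflect the complexity of one problem. They also showed that the Nash equilibria of finite games survive discounting.

The Factoring game has a hard problem written into its rules. Ordinary games do not, but their players can bring hard problems with them by talking before they play. We ask exactly how much hardness it takes for such talk to go beyond what perfectly rational players can achieve. The answer turns out to be the same for every finite two-player game in which there is anything beyond to reach.

### 1.1 The Cheap Talk Game

In Chicken, each player swerves or dares. Two swervers get 7 each and two darers get 1 each. Otherwise the darer gets 8 and the swerver 3. No Nash equilibrium has total payoff above $34/3$. A mediator can raise the total to 12 by choosing uniformly among the three outcomes without a crash and telling each player only its own action. This is a correlated equilibrium [1].

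Two unbounded players cannot replace the mediator by a conversation. Given the transcript their actions are independent, so they play a mixture of Nash equilibria (see [3]). Dodis, Halevi and Rabin [6] showed that polynomial-time players can replace the mediator if *oblivious transfer* (OT) exists. In OT, Alice learns one of Bob's two bits and nothing about the other, while Bob does not learn which.

One might expect weaker cryptography to buy part of the gain, or to suffice in some games. We show that it does not.

**Main result (informal).** *The following are equivalent, each understood to hold for infinitely many values of the security parameter.*

1. *In some finite two-player game, talk achieves an equilibrium outcome that is not a mixture of Nash equilibria.*
2. *Oblivious transfer exists.*
3. *In every finite two-player game, talk achieves every correlated equilibrium with rational probabilities.*

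The new implication is from 1 to 2. For example, a conversation that earns a total of $34/3+0.001$ in Chicken can be turned into general secure two-party computation. The conversation may have any polynomial number of rounds.

The difficulty is that equilibrium is a weak form of secrecy. Alice may learn a great deal about Bob's action, provided it does not change her best response. We therefore work with everything the players can efficiently infer. In a suitable limit, their best estimates are given by two orthogonal projections $P$ and $Q$. If these commute, each player knows the other's belief, and the outcome is a mixture of Nash equilibria. If they do not, $PQP$ has spectrum strictly between 0 and 1. Summing approximate eigenvectors over many conversations then gives the players correlated Gaussians, with neither knowing more about the other's value than its own value reveals. From these we build OT.

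### 1.2 Further Discussion of the Model

In [7], each machine is told both discount rates. We tell it only its own rate and a common technology parameter, and require equilibrium for every polynomial relation between the rates. The equilibrium of [7] in which Alice wins the Factoring game also makes no use of the opponent's rate. Without this requirement, an equilibrium would constrain only adversaries with one fixed time bound. At the end of Section 4 we state what our proof gives in the unmodified model.

The necessity proof uses only deviations that talk honestly and then change the final action. So it also applies to the computational Nash equilibria of [6], and to every refinement of them.

There are two limitations. The outcome must be a constant distance from the convex hull. Also, even if the equilibrium holds for all large parameters, we obtain OT only on an infinite set of them. We do not know whether this can be avoided.

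### 1.3 Related Work

Cryptographic cheap talk is due to Dodis, Halevi and Rabin [6] and Urbano and Vila [22]. The closest work is by Hubáček, Nielsen and Rosen [14], who relate payoffs inside the convex hull to one-way functions and payoffs outside it to OT. They derive OT from the ability to implement *all* payoffs of the second kind, which lets the reduction choose a convenient game and equilibrium. We derive it from any one equilibrium of any one game.

Haitner, Nissim, Omri, Shaltiel and Silbak [13] proved that a protocol with one-bit outputs either looks uncorrelated to an eavesdropper or gives infinitely-often key agreement. We borrow their idea of having honest parties run nearly optimal efficient forecasters along a subsequence. Our forecasters are the players themselves, and our conclusion is OT, which does not follow from key agreement in a black-box way [8]. Haitner, Mazor, Shaltiel and Silbak [12] obtain OT when the leakage about the outputs is suitably small. We assume no such bound.

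For unbounded parties, non-trivial finite correlations give OT [5, 16]. As noted in [12], those reductions wait for events that may be arbitrarily rare, so they do not apply to the views in an efficient protocol. We use the idea from [5] of discarding samples to manufacture erasures. Passing to Gaussians by summing independent samples goes back to Witsenhausen [23], and alternating conditional expectations appear in Samet [21]. Aumann and Brandenburger [2] observed that mutual knowledge of beliefs forces Nash equilibrium between two rational players.

## 2 Preliminaries

A game $G=(A_1,A_2,u_1,u_2)$ has finite action sets and positive rational payoffs. Let $\mathrm{CN}(G)$ be the convex hull of the product distributions $\alpha\otimes\beta$ of its Nash equilibria. This set is compact. A distribution $\mu$ on $A_1\times A_2$ is a *correlated equilibrium* if each action of positive probability is a best response to the conditional distribution of the opponent's action.

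All machines are uniform. An algorithm or protocol with parameter $n$ is *efficient* if it runs in probabilistic time polynomial in $n$. A party's *view* consists of $n$, its coins and the messages. We write $V_A,V_B$ for the views and $\mathbb E_n,\Pr_n$ for expectation and probability at parameter $n$. The letters $I,J$ denote infinite sets of parameters.

Consider an efficient protocol in which Alice outputs $e\in\{0,1\}$ and $z\in\{\pm1\}$, and Bob outputs $s_0,s_1\in\{\pm1\}$. It is an *$\eta$-weak OT on $J$* if, for every efficient $\pm1$-valued $D$, each of

$$\Pr\nolimits_n[z\ne s_e],\qquad |\mathbb E_n[D(V_A)\,s_{1-e}]|,\qquad |\mathbb E_n[D(V_B)\,(-1)^e]|$$

has limit superior at most $\eta$ along $J$. It is an *OT on $J$* if all three are negligible along $J$. This is the usual randomized form of semi-honest OT.

We use two known results. Their reductions are black-box and keep the security parameter fixed, so they apply on any set $J$.

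**Fact A** (Wullschleger [24, Chapter 7]). *There is an absolute constant $\eta_0>0$ such that an $\eta_0$-weak OT on $J$ yields an OT on $J$.*

The definition in [24] also tells the adversary whether $z=s_e$. This changes its advantage by at most $2\Pr_n[z\neq s_e]$, which we absorb into $\eta_0$.

**Fact B** (secure computation with abort [10, 11]). *Suppose OT exists on $J$, and let $\mu$ be a distribution on $A_1\times A_2$ with rational probabilities. There is an efficient protocol whose honest outputs converge in distribution to $\mu$ along $J$. For any efficient cheating party with a finite output set, the pair of outputs is within $o(1)$ along $J$ of a distribution achievable in the following ideal process. A pair is drawn from $\mu$. The cheater sees its own component, decides whether the honest party receives the other component or $\bot$, and chooses its own output.*

## 3 Our Model

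**Discounted talk.** Fix a game $G$. Given a technology parameter $n$ and positive integers $c,d$, Alice has discount rate $\epsilon=n^{-c}$ and Bob has rate $\delta=n^{-d}$. Each plays a probabilistic interactive Turing machine, whose input is $n$ and the reciprocal of its owner's rate. There is no bound on running time. The machines alternate messages until one ends the conversation, and each privately outputs an action.

If the actions are $a,b$ and the machines take $t_1,t_2$ steps, the payoffs are

$$(1-\epsilon)^{t_1}u_1(a,b)\qquad\text{and}\qquad(1-\delta)^{t_2}u_2(a,b).$$

A machine that never acts earns 0. Its opponent's undiscounted payoff may then be any number between 0 and the largest payoff of $G$.

As in [7], a pair $(M,N)$ is a *uniform equilibrium* along $I$ if, for each machine that a player could use instead, the gain in expected payoff has limit superior at most 0 along $I$. We say that $(M,N)$ *implements $\mu$ on $I$* if there is a $c_0$ such that, for all $c,d\ge c_0$, the following hold along $I$:

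- $(M,N)$ is a uniform equilibrium;
- the action pair converges in distribution to $\mu$;
- the expected discounted payoffs converge to $u_1(\mu)$ and $u_2(\mu)$.

**Beliefs.** Let $\pi$ be an efficient protocol. Give each party countably many private spare random tapes, which $\pi$ does not use. A *feature* of Alice is a deterministic polynomial-time machine with a finite output set that reads her view and finitely many of her spare tapes. Bob's features are defined in the same way. A finite tuple of one party's features is a feature. We also call any real function of a feature a feature, since it is specified by a finite table.

There are countably many feature machines. By diagonalization, every $I$ has an infinite subset $J$ along which the joint law of every finite list of features of the two parties converges. By Kolmogorov's extension theorem, these limits are the laws of random variables on a single probability space $\Omega$. We call it the *limit space of $\pi$ along $J$*. We use the same name for a feature and its limit variable. Expectations and norms without the subscript $n$ refer to $\Omega$ or its powers.

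Let $\mathcal A$ and $\mathcal B$ be the $\sigma$-fields generated by Alice's and Bob's features, with null sets adjoined. Define

$$P=\mathbb E[\,\cdot\mid\mathcal A],\qquad Q=\mathbb E[\,\cdot\mid\mathcal B].$$

These are orthogonal projections on $L^2(\Omega)$. The events determined by a feature of Alice form an algebra that generates $\mathcal A$. Hence her real features are dense in $L^2(\mathcal A)$, and every finite-valued $\mathcal A$-measurable variable agrees with one of her features outside an event of arbitrarily small probability. The same holds for Bob.

## 4 The Cheap Talk Game

We first show that any departure from the convex hull requires OT.

**Theorem 1.** *Let $G$ be a finite two-player game. If some $\mu\notin\mathrm{CN}(G)$ is implementable on $I$, then OT exists on an infinite subset of $I$.*

The theorem follows from a stronger statement that does not mention discounting.

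**Lemma 2.** *Let $\pi$ be an efficient protocol whose outputs $(a,b)$ converge in distribution along $I$ to $\mu\notin\mathrm{CN}(G)$. Suppose that for all action-valued features $a'$ of Alice and $b'$ of Bob,*

$$\limsup_{n\in I}\mathbb E_n u_1(a',b)\le u_1(\mu),\qquad \limsup_{n\in I}\mathbb E_n u_2(a,b')\le u_2(\mu).$$

*Then OT exists on an infinite subset of $I$.*

*Proof of Theorem 1.* Let $(M,N)$ implement $\mu$, and first take $c=d=c_0$. Payoffs are positive and the loss from discounting tends to 0. So both machines finish within $n^{c_0}$ steps with probability $1-o(1)$. Let $\pi$ run them on these inputs, cutting each off with a default action after $n^{c_0}$ steps. Then $\pi$ is efficient and its outputs converge to $\mu$.

Given a feature $a'$, let $M'$ ignore its discount rate, run Alice's side of $\pi$, and play $a'$. For some $c\ge c_0$ it takes $O(n^{c-1})$ steps. In the game with exponents $(c,c_0)$, Bob's input is unchanged, so $M'$ earns at least $\mathbb E_n u_1(a',b)-o(1)$. The machine $M$ earns $u_1(\mu)+o(1)$ in that game. The equilibrium condition gives the first inequality of Lemma 2, and the second is symmetric. ∎

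The main ingredient of Lemma 2 is the following dichotomy.

**Lemma 3.** *Suppose $PQ\ne QP$ in the limit space of an efficient protocol along $J$. Then for every $\eta>0$ there is an $\eta$-weak OT on $J$. Hence, by Fact A, OT exists on $J$.*

*Proof of Lemma 2.* Form the limit space along some $J\subseteq I$. By Lemma 3, it suffices to show that $PQ=QP$ would imply $\mu\in\mathrm{CN}(G)$. Define the players' beliefs about each other's actions by

$$\alpha_i=Q\mathbf 1[a=i],\qquad \beta_j=P\mathbf 1[b=j].$$

If the projections commute, then $\beta_j=PQ\mathbf 1[b=j]=Q\beta_j$. So Alice's belief $\beta$ is $\mathcal B$-measurable. Conditioning first on $\mathcal A$ and then on $\mathcal B$ gives

$$\mu(i,j)=\mathbb E[\mathbf 1[a=i]\,\beta_j]=\mathbb E[\alpha_i\beta_j].$$

Let $a^*$ be the first best response to $\beta$ in a fixed ordering of $A_1$. It is $\mathcal A$-measurable, so features approximate it. The hypothesis therefore gives

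$$\mathbb E\max_i u_1(i,\beta)=\mathbb E\,u_1(a^*,b)\le u_1(\mu)=\mathbb E\,u_1(\alpha,\beta).$$

Thus $\alpha$ is almost surely a best response to $\beta$. Symmetrically, $\beta$ is almost surely a best response to $\alpha$. So $\mu=\mathbb E[\alpha\otimes\beta]$ lies in $\mathrm{CN}(G)$. ∎

To prove Lemma 3, we need to know that the limit space also bounds what can be learned from several executions. A subscript $i$ on a feature refers to execution $i$, and $\mathcal A^k$ is the product $\sigma$-field on $\Omega^k$.

**Lemma 4.** *Run $\pi$ independently $k$ times, where $k$ is constant. Let $f$ be a feature of Alice, $g$ a feature of Bob, and $\Phi$ a real function of $(f_1,\dots,f_k,g_1,\dots,g_k)$. Let $D$ be an efficient algorithm with values in $\{-1,0,1\}$ that reads Alice's $k$ views and finitely many of her spare tapes. Then*

$$\limsup_{n\in J}|\mathbb E_n[D\Phi]|\le\big\|\mathbb E[\Phi\mid\mathcal A^k]\big\|_1 .$$

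*The same holds with the parties exchanged.*

*Proof.* We may assume $|\Phi|\le1$. Let $p(y)=P\mathbf 1[g=y]$. Given $\gamma>0$, choose a feature $q$ of Alice, whose values are probability vectors with dyadic entries, such that $\mathbb E\sum_y|p(y)-q(y)|\le\gamma$.

For $i=1,\dots,k$ in turn, replace the argument $g_i$ of $\Phi$ by a fresh sample from $q_i$. Consider step $i$. The other executions, the earlier samples and the coins of $D$ can all be generated efficiently from unused spare tapes of Alice in execution $i$. So the value of $D\Phi$ with $y$ in place of $g_i$ is a feature $K_y$ of Alice in that execution, and $|K_y|\le1$. The difference between the expectations before and after the step is

$$\sum_y\mathbb E_n\big[K_y(\mathbf 1[g=y]-q(y))\big]\ \longrightarrow\ \sum_y\mathbb E\big[K_y(p(y)-q(y))\big].$$

The limit is at most $\gamma$ in absolute value.

After $k$ steps the expectation is $\mathbb E_n[D\Phi_q]$, where

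$$\Phi_q=\sum_{y_1,\dots,y_k}\Phi(f_1,\dots,f_k,y_1,\dots,y_k)\prod_i q_i(y_i).$$

Its absolute value is at most $\mathbb E_n|\Phi_q|$, which tends to $\|\Phi_q\|_1$. Define $\Phi_p$ in the same way. Then $\|\Phi_q-\Phi_p\|_1\le k\gamma$ and $\Phi_p=\mathbb E[\Phi\mid\mathcal A^k]$. The claimed bound thus holds up to $2k\gamma$, and $\gamma$ was arbitrary. ∎

*Proof of Lemma 3.* Fix $\eta\in(0,1)$, and put $\lambda=\ln(2/\eta)$ and $\zeta=\eta/(4\lambda+4)$. Every parameter chosen below is independent of $n$.

**Step 1: two features that predict each other.** We claim there is $\sigma\in(0,1)$ such that, for every $\theta>0$, there are real features $f$ of Alice and $g$ of Bob with mean 0 and variance 1 satisfying

$$\|Pg-\sigma f\|_2\le\theta,\qquad\|Qf-\sigma g\|_2\le\theta.\tag{1}$$

The operator $T=PQP$ is self-adjoint, with spectrum in $[0,1]$. We have $T-T^2=R^*R$ for $R=(1-P)QP$. If the spectrum were contained in $\{0,1\}$, then $R=0$. This would make $QP=PQP$ self-adjoint, giving $QP=PQ$. So the spectrum contains a point $\sigma^2\in(0,1)$.

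For small $\kappa>0$, take a unit vector $\bar f$ in the spectral subspace of $T$ for $[\sigma^2-\kappa,\sigma^2+\kappa]\subset(0,1)$. This subspace lies in the range of $T$, so $P\bar f=\bar f$. It is orthogonal to the constants, which $T$ fixes, so $\bar f$ has mean 0. Put $\bar g=Q\bar f/\sigma$. Then $\bar g$ has mean 0, and

$$\|P\bar g-\sigma\bar f\|_2=\frac{\|T\bar f-\sigma^2\bar f\|_2}{\sigma}\le\frac\kappa\sigma,\qquad \big|\|\bar g\|_2^2-1\big|=\Big|\frac{\langle T\bar f,\bar f\rangle}{\sigma^2}-1\Big|\le\frac{\kappa}{\sigma^2}.$$

Take $\kappa$ small, approximate $\bar f$ and $\bar g$ in $L^2$ by features, then center and normalize. This gives (1).

**Step 2: windows for Gaussians.** Let $\tau^2=1-\sigma^2$, and let $\psi$ be the density of $N(0,\tau^2)$. For bounded $\varphi$, define

$$U\varphi(x)=\int\varphi(y)\,\psi(y-\sigma x)\,dy.$$

For $0<w<t/2$, let $L=[-w,w]$ and $H=\{x:||x|-t|\le w\}$. Let $\ell$ and $h$ be their indicators, and let $h^*(x)=\operatorname{sgn}(x)h(x)$. We choose $t$ and $w$ so that

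$$Uh(x)-\operatorname{sgn}(x)\,Uh^*(x)\le\zeta\,Uh(x)\qquad(x\in H),\tag{2}$$

$$|Uh^*(x)|\le\zeta\,Uh(x)\qquad(x\in L),\tag{3}$$

$$|Uh(x)U\ell(x')-U\ell(x)Uh(x')|\le\zeta\,Uh(x)U\ell(x')\qquad(x,x'\in H).\tag{4}$$

To see that this is possible, fix $t$ and let $w\to0$. After division by $2w$, the functions $Uh$, $Uh^*$ and $U\ell$ converge uniformly to

$$\psi(t-\sigma x)+\psi(t+\sigma x),\qquad \psi(t-\sigma x)-\psi(t+\sigma x),\qquad\psi(\sigma x).$$

The second limit vanishes at 0, which gives (3) for small $w$. The first and third are positive, continuous and even, which gives (4) for small $w$. At $x=\pm t$, the left side of (2) divided by $Uh(x)$ tends to $2/(1+\exp(2\sigma t^2/\tau^2))$. So we take $t$ large and then $w$ small.

**Step 3: obtaining the Gaussians.** On $\Omega^k$, let

$$X=k^{-1/2}\sum_if_i,\qquad Y=k^{-1/2}\sum_ig_i.$$

We claim that for every $\gamma>0$ we can choose $f,g,k$ so that, for each $\varphi\in\{h,h^*,\ell\}$,

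$$\big\|\mathbb E[\varphi(Y)\mid\mathcal A^k]-U\varphi(X)\big\|_1\le\gamma,\qquad\big\|\mathbb E[\varphi(X)\mid\mathcal B^k]-U\varphi(Y)\big\|_1\le\gamma,\tag{5}$$

and so that $\Pr[X\in H]$ and $\Pr[X\in L]$ are within $\gamma$ of their standard normal values.

Take $f,g$ satisfying (1). Given $\mathcal A^k$, the $g_i$ are independent, and $Y$ has mean and variance

$$m=k^{-1/2}\sum_i(Pg)_i,\qquad v=\frac1k\sum_i\big(P(g^2)-(Pg)^2\big)_i .$$

The variables $(Pg-\sigma f)_i$ are independent with mean 0. Hence $\|m-\sigma X\|_2\le\theta$ *for every $k$*. As $k\to\infty$, the variance $v$ tends in probability to $1-\|Pg\|_2^2$, which is within $2\theta$ of $\tau^2$.

On the event $v\ge\tau^2/2$, the Berry–Esseen theorem puts the conditional law of $Y$ within Kolmogorov distance $O(\|g\|_\infty/(\tau\sqrt k))$ of $N(m,v)$. On the same event, the distance from $N(m,v)$ to $N(\sigma X,\tau^2)$ is

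$$O\big(|m-\sigma X|/\tau+|v-\tau^2|/\tau^2\big).$$

Each $\varphi$ is a signed sum of at most two indicators of intervals. So the first inequality of (5) holds if we take $\theta$ small, then fix $f$ and $g$, and then take $k$ large. The second is symmetric. The claim about the law of $X$ is the central limit theorem.

**Step 4: one trial.** A trial runs $\pi$ independently $2k$ times, producing two independent copies $(X_0,Y_0)$ and $(X_1,Y_1)$ of $(X,Y)$.

- Alice accepts if $X_e\in H$ and $X_{1-e}\in L$ for some $e$, which is then unique. She sets $z=\operatorname{sgn}X_e$.
- Bob accepts if $Y_0,Y_1\in H$. He sets $s_j=\operatorname{sgn}Y_j$.

These decisions are given by finite tables of feature values, so a trial is efficient. Let $\chi_j=h(X_j)\ell(X_{1-j})$. The indicator that both accept is $W=(\chi_0+\chi_1)h(Y_0)h(Y_1)$. Put $\rho=\mathbb EW$, and define

$$W_A=(\chi_0+\chi_1)\,Uh(X_0)\,Uh(X_1),$$

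$$W_B=h(Y_0)h(Y_1)\big(Uh(Y_0)U\ell(Y_1)+U\ell(Y_0)Uh(Y_1)\big).$$

Conditional expectations factor over the two copies, and all factors are bounded by 1. So (5) shows that $\mathbb EW_A$ and $\mathbb EW_B$ both equal $\rho+O(\gamma)$, with absolute implied constants. Since $Uh$ has a positive minimum on $H\cup L$, it follows that $\rho$ stays bounded away from 0 as $\gamma\to0$.

In the same way, up to errors of $O(\gamma)$ in $L^1$,

$$\mathbb E[W\mathbf 1[z\ne s_e]\mid\mathcal A^{2k}]\approx\tfrac12\sum_j\chi_j\big(Uh(X_j)-\operatorname{sgn}(X_j)Uh^*(X_j)\big)Uh(X_{1-j}),$$

$$\mathbb E[Ws_{1-e}\mid\mathcal A^{2k}]\approx\sum_j\chi_j\,Uh(X_j)\,Uh^*(X_{1-j}),$$

$$\mathbb E[W(-1)^e\mid\mathcal B^{2k}]\approx h(Y_0)h(Y_1)\big(Uh(Y_0)U\ell(Y_1)-U\ell(Y_0)Uh(Y_1)\big).$$

By (2), (3) and (4), the right sides are bounded in absolute value by $\zeta W_A$, $\zeta W_A$ and $\zeta W_B$ respectively. Each left side therefore has $L^1$ norm at most $\zeta\rho+O(\gamma)$. Fix $\gamma$ so small that $\rho>0$ and all three norms are at most $2\zeta\rho$.

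**Step 5: repetition.** The parties run $r=\lceil\lambda/\rho\rceil$ trials and announce which ones they accept. They take their outputs from the first trial that both accept, and use default outputs if there is none. Along $J$, the probability that there is none tends to $(1-\rho)^r\le\eta/2$.

Let $D$ be an efficient predictor of $s_{1-e}$ from Alice's view. For $j\le r$, define an algorithm $D_j$ on her view of a single trial, as follows. It places that trial in position $j$, sets Bob's announcement for it to "accept", and simulates both parties in all other trials. It outputs 0 if both accepted an earlier trial, and otherwise runs $D$. Then

$$\mathbb E_n\big[D\,s_{1-e}\,\mathbf 1[\text{trial } j\text{ is used}]\big]=\mathbb E_n[D_j\,Ws_{1-e}].$$

By Lemma 4 and Step 4, the absolute value has limit superior at most $2\zeta\rho$. Summing over $j$ bounds the limit superior of Alice's advantage by

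$$2\zeta\rho r+\eta/2\le2\zeta(\lambda+1)+\eta/2=\eta.$$

The same argument with $W(-1)^e$ bounds Bob's advantage. A union bound over the trials gives the same bound for $\Pr_n[z\ne s_e]$. ∎

Next we turn to the converse. The argument is that of Dodis, Halevi and Rabin [6], and we only check that it survives discounting.

**Theorem 5.** *If OT exists on $J$, then every correlated equilibrium $\mu$ with rational probabilities, in every finite two-player game, is implementable on $J$.*

*Proof.* The machines run the protocol of Fact B and play its outputs. On $\bot$, Bob plays a rational mixed action attaining $v_1=\min_\beta\max_a u_1(a,\beta)$, sampled to within $o(1)$. Alice does the analogous thing. For large $c,d$, the loss from discounting vanishes.

Consider any deviating machine for Alice. Paths longer than $n^{c+1}$ contribute $o(1)$ to her payoff. So it suffices to bound the undiscounted payoff of the machine cut off at that time. That machine is efficient, so we may pass to the ideal process.

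Suppose her recommendation is $a$. If she lets Bob receive his, she expects at most $\max_{a'}u_1(a',\mu(\cdot\mid a))$. If she aborts, she expects at most $v_1$, which is no larger. The maximum is attained at $a'=a$, so she earns at most $u_1(\mu)+o(1)$ overall. The argument for Bob is symmetric. ∎

Theorems 1 and 5, with the example of Chicken, give the zero-one law.

**Corollary 6.** *For every infinite set $I$, the following are equivalent.*

1. *For some finite two-player game $G$, some $\mu\notin\mathrm{CN}(G)$ is implementable on an infinite subset of $I$.*
2. *OT exists on an infinite subset of $I$.*
3. *There is an infinite subset of $I$ on which all rational correlated equilibria of all finite two-player games are implementable.*

Finally, suppose both rates are public, as in [7], with $\epsilon=\delta=1/n$. Apart from Fact A, the proofs of Lemmas 2–4 use only that efficient machines form a countable class closed under a constant number of calls. This remains true if "efficient" means time $o(n)$, and such deviations lose nothing to discounting in the limit. So a uniform equilibrium in $o(n)$-time machines with limiting outcome outside $\mathrm{CN}(G)$ gives, for every $\eta>0$, an $\eta$-weak OT on an infinite set that runs in time $o(n)$ and resists all $o(n)$-time predictors.

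## 5 Properties of Efficient Conversations

We prove two further results. The first explains the form of our reduction, and the second applies the dichotomy to players with private inputs.

Our OT protocol uses new features of the players' views. One might hope to use only their actions. We show that this is impossible in the information-theoretic setting. The proof uses the less-noisy order of Körner and Marton [17], which plays a similar role for key agreement in [9, 20].

**Theorem 7.** *There are a finite game $G$, a distribution $\mu\notin\mathrm{CN}(G)$, and a mediator with the following properties. The mediator gives each player a recommendation, drawn according to $\mu$, and a side signal. Obedience is an equilibrium. Yet no protocol that uses only the recommendations, from any finite number of independent calls, is a $0.1$-weak OT against unbounded predictors who also see their party's side signals.*

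*Proof.* Let $\theta>0$ be a small rational and $S=\{\pm1\}^2$. Each player has four *plain* actions, the elements of $S$, which pay 3. Each also has four *bets* $(j,\pm)$, for $j=1,2$. A bet pays $3\pm y_j-\theta$, where $y$ is the opponent's plain action, or $y=0$ if the opponent bets. For $x,y\in S$, set

$$\mu(x,y)=\frac{1+0.55\,\theta^2\,x^{\mathsf T}Ky}{16},\qquad K=\begin{pmatrix}1&1\\1&-1\end{pmatrix}.$$

In a Nash equilibrium supported on plain actions, both mean vectors lie in $[-\theta,\theta]^2$. Hence $\mathbb E[x^{\mathsf T}Ky]\le2\theta^2$, which is the CHSH inequality [4]. Under $\mu$ this expectation is $2.2\,\theta^2$. So $\mu\notin\mathrm{CN}(G)$.

Put $m_x=0.55\,\theta^2Kx$. Alice's signal $Z\in S$ is defined by

$$\Pr[Z=v,\ y\mid x]=\frac{1+\langle m_x+0.9\,\theta v,\ y\rangle}{16},$$

and Bob's is defined symmetrically. Given $x$ and $Z$, the mean of $y$ is $m_x+0.9\,\theta Z$. For small $\theta$ this lies in $[-\theta,\theta]^2$, so obedience is an equilibrium.

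There is a second way to generate $\mu$. Let $\kappa^2=0.55\sqrt2<0.78$ and $r_v=\kappa\theta Kv/\sqrt2$. Draw $C\in S$ uniformly. Then draw $x$ and $y$ independently, with probabilities $(1+\kappa\theta\langle C,x\rangle)/4$ and $(1+\langle r_C,y\rangle)/4$. Averaging over $C$ gives $\mu$.

Fix $x$, and write $\omega(y)=y/(1+\langle m_x,y\rangle)$. The channels from $y$ to $Z$ and to $C$ are

$$\Pr[Z=v\mid x,y]=\tfrac14\big(1+\langle0.9\,\theta v,\omega(y)\rangle\big),$$

$$\Pr[C=v\mid x,y]=\Pr[C=v\mid x]\,\big(1+\langle r_v-m_x,\omega(y)\rangle\big).$$

Take any two laws for $y$, and let $\Delta$ be the difference between their means of $\omega(y)$. All output probabilities are $1/4+O(\theta)$. By Taylor's theorem, the relative entropy between the two output laws $p,p'$ is $(2+O(\theta))\sum_v(p_v-p'_v)^2$ nats. This equals

$$(0.81+O(\theta))\,\theta^2|\Delta|^2/2\ \text{ for }Z,\qquad(\kappa^2+O(\theta))\,\theta^2|\Delta|^2/2\ \text{ for }C.$$

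For small $\theta$, the second is always at most the first. Mutual information is an average of such relative entropies. So, under any joint law of $y$ and a secret, passing $y$ through the second channel reveals no more about the secret than passing it through the first.

Now suppose a $0.1$-weak OT exists that uses $k$ calls. Given all recommendations, generate the signals and $C_1,\dots,C_k$ independently. The binary entropy of $p$ is at least $2\min(p,1-p)$. Therefore $s_{1-e}$ has entropy at least $0.9$ bits given Alice's view and $Z_1,\dots,Z_k$.

Replace each $Z_i$ by $C_i$ in turn. Conditional on her view and the other coordinates, the secret affects coordinate $i$ only through $y_i$. By the comparison above, the entropy never decreases. Pinsker's inequality then bounds her advantage given $C_1,\dots,C_k$ by $\sqrt{0.2\ln2}<0.38$. The same bound holds for Bob's advantage in predicting $e$.

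Condition on $C_1,\dots,C_k$ and the transcript. The two views are now independent. Let $p_j$ be the conditional probability that $e=j$, and let $b_j$ be the absolute value of the conditional mean of $s_j$. The conditional mean of $zs_e$ is at most

$$p_0b_0+p_1b_1\le(p_0b_1+p_1b_0)+|p_0-p_1|.$$

Alice can predict $s_{1-e}$ with advantage equal to the first term, and Bob can predict $e$ with advantage equal to the second. Hence $\mathbb E[zs_e]<0.76$. But correctness requires $\mathbb E[zs_e]\ge0.8$, a contradiction. ∎

Next, let the players hold private inputs $x$ and $y$ from fixed finite sets. An efficient protocol *computes $F$ privately on $I$* if the following hold along $I$:

- both parties output $F(x,y)$ with probability $1-o(1)$;
- whenever $F(x,y)=F(x',y)$, every efficient algorithm has advantage $o(1)$ in distinguishing Bob's views on these two input pairs;
- the symmetric condition holds for Alice.

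Kushilevitz [18] showed that $F$ has no perfectly private protocol for unbounded parties exactly when its table contains a *forbidden rectangle*. This is a non-constant subtable whose rows are connected under the relation "agree in some column of the subtable", and whose columns are connected in the same way. Some such functions are complete and so imply OT [15]. For the others, black-box use of public-key encryption is known to be insufficient [19]. We show that, for constant-round protocols, all of them imply OT.

**Theorem 8.** *Suppose the finite function $F$ has no perfectly private protocol. If an efficient protocol with a constant number of messages computes $F$ privately on $I$, then OT exists on an infinite subset of $I$.*

*Proof.* Suppose not. Let the parties choose independent inputs from a forbidden rectangle, uniformly up to $o(1)$, and toss all coins at the start. Form the limit space along some $J\subseteq I$. Let $\mathcal A_i$ and $\mathcal B_i$ be generated by the features that read no message after the $i$th. Lemma 3, applied to the protocol stopped at that point, shows that their projections commute.

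We show by induction that $y$ is independent of $\mathcal A_i$ and $x$ is independent of $\mathcal B_i$. This is clear for $i=0$. Suppose Alice sends message $i$, the other case being symmetric. She could compute it beforehand, so $\mathcal A_i=\mathcal A_{i-1}$, and $y$ is independent of $\mathcal A_i$.

Let $\alpha_j=\Pr[x=j\mid\mathcal B_i]$. By commutation, $\alpha$ is $\mathcal A_i$-measurable, and hence independent of $y$. If $F(j,y_0)=F(j',y_0)$, then privacy gives

$$\mathbb E\big[D\,\mathbf 1[y=y_0]\,(\alpha_j-\alpha_{j'})\big]=0$$

for every real feature $D$ of Bob at time $i$. By density, $\alpha_j=\alpha_{j'}$ almost surely on $\{y=y_0\}$. By independence, the equality holds almost surely on the whole space. The rows are connected, so $\alpha$ is almost surely uniform. Thus $x$ is independent of $\mathcal B_i$, completing the induction.

At the end, both $y$ and $F(x,y)$ are measurable for Bob, while $x$ is independent of his $\sigma$-field. So every column of the rectangle is constant. Likewise every row is constant. The rectangle is therefore constant, a contradiction. ∎
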